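# A complete embedded minimal surface in a slab, and a counterexample to the Liouville conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a complete, embedded, nonflat minimal surface lying between two parallel planes of $\mathbb R^3$. In particular, a complete embedded minimal surface in $\mathbb R^3$ need not be proper. The same method gives a properly embedded minimal surface in $\mathbb R^3$ with a nonconstant positive harmonic function.

## 1. Introduction

Jorge and Xavier [JX] found a complete nonflat minimal surface in a slab, and Nadirashvili [Na] found one in a ball. By related methods, Morales [Mo] constructed a proper minimal surface conformal to the disk, and Alarcón [Al] did the same for maximal surfaces in $\mathbb L^3$. These methods do not control self-intersections. Two central problems ask whether such phenomena occur for **embedded** minimal surfaces in $\mathbb R^3$.

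**The embedded Calabi–Yau problem.** Must a connected, complete, embedded minimal surface be proper? Can a nonflat one lie in a half-space? A proper one cannot [HM]. Properness is known under each of the following hypotheses:

- finite topology (Colding–Minicozzi [CM]);
- positive injectivity radius (Meeks–Rosenberg [MR1]);
- finite genus and countably many ends (Meeks–Pérez–Ros [MPR2]).

Martín, Meeks, Nadirashvili, Pérez and Ros conjectured that nonproper examples of infinite genus exist; see [MP, MPR2]. Traizet's example with unbounded curvature [T2] is proper. Nonproper examples are known in $\mathbb H^2\times\mathbb R$ [RT]. Aryan and McWeeney [AM] recently constructed nonproper hypersurfaces in $\mathbb R^n$ for $n\ge4$, and asked for an example in $\mathbb R^3$.

**Theorem A.** *For every sufficiently small $h>0$ there is a connected, complete, embedded, doubly periodic minimal surface $M$ without boundary in the slab $\{(x,y,z):|y|<h\}$. It is properly embedded in this open slab, and its closure is $M\cup\{y=\pm h\}$. In particular, $M$ is nonflat, is not proper in $\mathbb R^3$, and carries a nonconstant bounded harmonic function.*

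**The Liouville conjecture.** Meeks conjectured that every positive harmonic function on a connected properly embedded minimal surface in $\mathbb R^3$ is constant; see [MP]. This is known for surfaces of finite genus (see [MPR2]), surfaces with two limit ends [CKMR], and doubly or triply periodic surfaces [MPR1]. Under a curvature bound, bounded harmonic functions are constant [Ne].

**Theorem B.** *There is a connected, properly embedded, singly periodic minimal surface in $\mathbb R^3$ that carries a nonconstant positive harmonic function.*

We do not settle whether a complete embedded minimal surface can lie in a ball. The function in Theorem B is unbounded.

**Method.** We take an infinite planar network, multiply it by the $z$-axis, and replace its singular lines by saddle towers, in the spirit of Traizet [T1] and Kapouleas [Kap]. For Theorem A the network consists of billiard paths that repeatedly split into two paths of about half the slope. They have infinite length and bounded $y$-coordinate.

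The network becomes arbitrarily dense, so the periods of the towers must tend to zero. The difficulty is that coarse towers disturb fine ones. We prove that these disturbances decay exponentially along the network, while the Jacobi operator has a right inverse whose norm grows only polynomially. Both facts come from a quantitative version of the Dirichlet–Neumann bracketing of Montiel and Ros [MoR]. For related index computations on towers, see [W].

**Conventions.** The $z$-direction is called vertical. Put
$$\lambda_k=2^{k/2}\lambda_0,\qquad \delta_k=e^{-\sqrt{\lambda_k}}.$$
We choose exponents $C_0,C_1,C_2$ in that order, and then take $\lambda_0$ large. The letter $C$ denotes constants independent of $k$ and $\lambda_0$. A quantity is *$k$-negligible* if it is at most $\delta_k^{1/C}$. This property survives multiplication by $\lambda_k^C$. We write
$$J=\Delta+|A|^2,\qquad q(u)=\int|\nabla u|^2-|A|^2u^2 .$$

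## 2. Two saddle towers

Let $\lambda\ge\lambda_0$. In this section constants depend only on $C_0$. On the closed upper half-plane $D$, including $\infty$, consider
$$X=\operatorname{Re}\int\big(1-G^2,\;2G,\;i(1+G^2)\big)\,\omega,\qquad N=\frac{(2\operatorname{Re}G,\;|G|^2-1,\;2\operatorname{Im}G)}{1+|G|^2}.$$

**The crossing** is Scherk's tower. For $\lambda^{-C_0}\le2\theta\le\lambda_0^{-1}$, put $a=\tan(\theta/2)$ and $G=\zeta$. Let $\omega$ be a real multiple of $d\zeta/((\zeta^2-a^2)(\zeta^2-a^{-2}))$ such that $(1+G^2)\omega$ has residues $\pm1$. The four wings have directions $(\pm\cos\theta,\pm\sin\theta)$. Let $\Gamma\subset\partial D$ be the set $a<|\zeta|<1/a$.

**The fork** has six wings, with directions $(\pm\cos\alpha,-\sin\alpha)$ and $(\pm\cos\alpha_i,\sin\alpha_i)$, $i=1,2$. Here $\lambda^{-2}\le\alpha\le3\lambda^{-2}$ and
$$\sin\alpha_1=\tfrac{1-\tau}2\sin\alpha,\qquad \sin\alpha_2=\tfrac{1+\tau}2\sin\alpha,\qquad \lambda^{-2}\le\tau\le2\lambda^{-2}.\tag{1}$$
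Put
$$(g_1,g_2,g_3)=\big(-\cot\tfrac\alpha2,\,-\tan\tfrac{\alpha_1}2,\,\cot\tfrac{\alpha_2}2\big),\qquad w_i=\frac{(-1)^i}{1+g_i^2}.$$
By (1), $\sum w_ig_i=0$. The sum $\sum w_i\sqrt{4r^2+g_i^2}$ is negative at $r=0$ and positive at $r=1/2$. Let $r\in(0,1/2)$ be a zero of it. Define
$$G=r(\zeta-1/\zeta),\qquad \omega=\sum_{i=1}^3\frac{2w_ip_i\,d\zeta}{\zeta^2-p_i^2},$$
where $(p_1,p_2,p_3)=(a,b,c)$ are the positive solutions of $G(p_i)=g_i$. The two vanishing sums say that $\sum w_ip_i=\sum w_i/p_i=0$. Hence $\omega$ is a multiple of $\zeta^2d\zeta/\prod(\zeta^2-p_i^2)$.

The equation for $r$ gives $16r^2=(\alpha+\alpha_2)^2-\alpha_1^2+O(\alpha^4)$. So, as $\lambda\to\infty$,
$$4r^2\sim\alpha\alpha_2,\qquad b^2\to\tfrac12,\qquad ab\sim r^2,\qquad bc\sim r^{-2}.\tag{2}$$
Let $\Gamma\subset\partial D$ be the set where $|\zeta|<a$ or $b<|\zeta|<c$.

**Geometry.** In both cases let $\Gamma'$ consist of the remaining boundary arcs. The map $X$ is regular away from the poles of $\omega$. The form $(1+G^2)\omega$ is real on $\partial D$ and has alternating residues $\pm1$. So $X(\Gamma)$ and $X(\Gamma')$ lie in two horizontal planes at distance $\pi$, which the surface meets orthogonally.

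The wing directions occur in strict cyclic order. The conjugate surface is therefore the Jenkins–Serrin graph over a strictly convex equilateral polygon. The conjugate of such a graph extends by reflection to a properly embedded minimal surface, Karcher's saddle tower [Kar, PT]. Ours has vertical period $2\pi$.

The poles of $\omega$ and the points $0,\infty$ have mutual spherical distances at least $\lambda^{-C}$. The formulas thus give the following bounds.

- We have $|A|\le\lambda^C$.
- Each wing has conformal coordinates $(s,z)$, $s\ge0$, in which $X=(p+sd+O(e^{-s}),z)$, with corresponding bounds on derivatives. Here $d$ is the wing direction and $|p|\le\lambda^C$.
- The rest of $X(D)$ is intrinsically $\lambda^C$-bi-Lipschitz to the unit disk.

A properly embedded minimal surface with $|A|\le1$ has an embedded tubular neighborhood of universal radius [MR2]. Consequently,
$$\text{two points of a tower at distance }d\le\lambda^{-C}\text{ have intrinsic distance at most }2d.\tag{3}$$

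**Cells.** A *cell* $P$ is the union of $X(D)$ and its reflection across $X(\Gamma)$. Let $\mu$ be the pullback of spherical area by $N$, so that $q(u)=\int|\nabla u|^2-2\int u^2d\mu$. On cells we use the norm $\|u\|^2=\int|\nabla u|^2+\int u^2d\mu$ and the $H^1$ space of the conformal compactification.

Each tower will come with a group of symmetries generated by reflections in vertical planes. For a crossing this group may be trivial. For a fork it is generated by $x\mapsto-x$, that is, by $\zeta\mapsto-\bar\zeta$. **All functions are invariant under this group.** Let $\mathcal T$ be the space of horizontal vectors that it fixes. Put $I=2$ for a crossing and $I=3$ for a fork.

**Lemma 1.**

(a) *On a subspace of $H^1(P)$ of codimension at most $I$, we have $q(u)\ge\lambda^{-C}\min_{T\in\mathcal T}\|u-T\cdot N\|^2$.*

(b) *On an $(I-1)$-dimensional space of functions vanishing on $\partial P$, we have $q(u)\le-\lambda^{-C}\|u\|^2$.*

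For the fork we need the sign of one small eigenvalue. Let $Q$ be the first quadrant of the $\zeta$-plane.

**Lemma 2.** *Let $G=r(\zeta-1/\zeta)$ on $Q$. Suppose that $r\to0$, that $b$ has a positive limit, and that $bcr^2\to1$. There is a nonzero $W\ge0$ with $\|W\|\le C$, vanishing on $(b,c)$ and for $|\zeta|\le r^{1/4}$, such that*
$$q(W)=2\pi r^2(1-b^2+o(1)),\qquad |q(W,v)|\le o(r)\,\|\nabla v\|_{L^2(|\zeta|>r^{1/4})}$$
*for all $v$ vanishing on $(b,c)$.*

*Proof.* Write $\zeta=e^{s+i\vartheta}$, use the metric $ds^2+d\vartheta^2$, and put $S=\log(1/r)$. For holomorphic $f$ set
$$U_f=\frac{2\operatorname{Im}f}{1+|f|^2},\qquad V_f=\frac{8|\zeta f'|^2}{(1+|f|^2)^2}.$$
Then $\Delta U_f+V_fU_f=0$, and $q(u)=\int|\nabla u|^2-V_Gu^2$. The function
$$F=r\sqrt{\frac{\zeta^2-b^2}{1-\zeta^2/c^2}}$$
maps $Q$ conformally onto itself. It is real on $(b,c)$ and imaginary on the rest of the boundary. So $U=U_F$ vanishes on $(b,c)$ and satisfies the Neumann condition elsewhere.

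Let $\chi$ increase linearly from $0$ to $1$ on $-S/4\le s\le-S/8$ and be constant on either side. Put $W=\chi U$. Integration by parts gives
$$q(W)=\int U^2|\nabla\chi|^2+\int(V_F-V_G)W^2,$$
$$q(W,v)=\int(U\nabla v-v\nabla U)\cdot\nabla\chi+\int(V_F-V_G)Wv.$$
The formulas for $F$ and $G$ yield these estimates.

- On the support of $\nabla\chi$, we have $U\le Cr$ and $|\nabla U|\le Cr^{5/4}$. Also $\int|\nabla\chi|^2\le C/S$.
- On $Z=\{S/4\le s\le7S/4\}$, both $F/G$ and $F'/G'$ equal $1+O(e^{-2s}+e^{2s-4S})$, and $V_G\le Ce^{-2|s-S|}$. Hence $|V_F-V_G|\le Cr^2$ and $|U-U_G|\le Cr^{1/2}$ there.
- On $\operatorname{supp}\chi\setminus Z$, we have $U\le Cr^{3/4}$. On its part in $n\le s\le n+1$, both potentials have $L^{4/3}$ norm at most $Cr^{3/2}\min(1,e^{2S-n})$. The only singularities are of order $|\zeta-b|^{-1}$ and $|\zeta/c-1|^{-1}$.

Since $v$ vanishes on $(b,c)$, its $L^4$ norm on $\operatorname{supp}\chi\cap\{n\le s\le n+1\}$ is at most $C(1+|n|)\|\nabla v\|_{L^2(s>-S/4)}$. Hölder's inequality now proves the bound for $q(W,v)$.

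Put $w=U-U_G$. The same estimates and Green's formula give
$$q(W)+o(r^2)=\int_Z(V_F-V_G)UU_G=\left[\int_0^{\pi/2}(w\,\partial_sU_G-U_G\,\partial_sw)\,d\vartheta\right]_{s=S/4}^{s=7S/4}.$$
The leading terms, which may be differentiated in $s$, are
$$U_G\sim2re^s\sin\vartheta,\qquad w\sim-(2-b^2)re^{-s}\sin\vartheta\qquad(s=S/4),$$
$$U_G\sim2r^{-1}e^{-s}\sin\vartheta,\qquad w\sim r^{-1}c^{-2}e^s\sin\vartheta\qquad(s=7S/4).$$
The bracket is therefore $-\pi b^2r^2+\pi(2-b^2)r^2+o(r^2)$. ∎

*Proof of Lemma 1.* Split $u$ into its even and odd parts $u^\pm$ across $\Gamma$. These are functions on $D$, and $u^-$ vanishes on $\Gamma$. The splitting is orthogonal for both $q$ and the norm.

*Crossing.* The Gauss map identifies $D$ with a hemisphere. Its Neumann eigenvalues are $0,2,2,6,\dots$, and the eigenfunctions for $2$ are $N_x,N_y$. Impose the two conditions $\int_Du^\pm d\mu=0$. Then $\|u^\pm-T^\pm\cdot N\|^2\le Cq(u^\pm)$ for some $T^\pm\in\mathcal T$. Since $\Gamma$ is almost the whole equator, the trace inequality gives $|T^-|^2\le Cq(u^-)$. This proves (a).

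For (b), cut off the constant $1$ logarithmically near the two short arcs $\Gamma'$, and extend it evenly across $\Gamma$.

*Fork.* We work on $Q$. The Gauss map identifies each of $Q_1=Q\cap\{|\zeta|<1\}$ and $Q_2=Q\cap\{|\zeta|>1\}$ with a quarter-sphere. Its Neumann eigenvalues are $0,2,6,\dots$, and the eigenfunction for $2$ is $N_y$. Thus, if
$$\int_{Q_1}v\,d\mu=\int_{Q_2}v\,d\mu=0,\tag{4}$$
there are numbers $T_1,T_2$ with $\sum_i\|v-T_iN_y\|_{Q_i}^2\le Cq(v)$.

Impose (4) on $u^+$. The common arc of $Q_1$ and $Q_2$ has spherical length comparable to $r$, and $|N_y|\ge1/2$ on it. Taking traces gives $r|T_1-T_2|^2\le Cq(u^+)$. Hence $r\|u^+-T_1N_y\|^2\le Cq(u^+)$.

Next let $v$ satisfy (4) and vanish on $\Gamma$. Traces on $(1,c)$ and $(0,a)$ give $T_2^2\le Cq(v)$ and $rT_1^2\le Cq(v)$. The set $Q_1\cap\{|\zeta|>r^{1/4}\}$ has $\mu$-measure $O(r^{3/2})$. Therefore
$$r\|v\|^2\le Cq(v),\qquad \int_{|\zeta|>r^{1/4}}|\nabla v|^2\le Cq(v).$$
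Since $b^2\to1/2$, Lemma 2 gives
$$q(v+tW)\ge\tfrac12\big(q(v)+t^2r^2\big)\ge C^{-1}r^2\|v+tW\|^2 .$$
The function $W$ does not satisfy (4). So the functions $v+tW$ form a subspace of codimension one among the possible $u^-$. We have imposed three conditions in all, which proves (a).

For (b), apply the inversion $\zeta\mapsto1/\bar\zeta$. It preserves $q$ and sends $\Gamma'\cap\partial Q$ to $(0,1/c)\cup(1/b,1/a)$. By (2), Lemma 2 applies to the pair $(1/b,1/a)$. It gives a function vanishing on these arcs, supported in $|\zeta|\ge r^{1/4}$, with $q\sim-2\pi r^2$.

As a second function, take a logarithmic cutoff supported in $r^{7/4}\le|\zeta|\le r^{1/4}$ and equal to $1$ on $r^{3/2}\le|\zeta|\le r^{1/2}$. For it, $q\to-2\pi$. The two supports do not overlap. Inverting back and extending evenly across $\Gamma$ proves (b). ∎

## 3. Cores

Put $\ell=\lambda^{C_1}$, with $C_1\ge3$ large, and let $m$ be an even integer between $\lambda^{C_2}$ and $2\lambda^{C_2}$. Truncate the wings of a tower at $s=\ell$. Cut off their $O(e^{-s})$ terms on $\ell-2\le s\le\ell-1$, respecting the symmetries, and scale by $1/m$.

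The resulting surface $K\subset\mathbb R^2\times(\mathbb R/2\pi\mathbb Z)$ is a *core*. It consists of $m$ truncated cells and is flat and vertical near its boundary. Its mean curvature is at most $e^{-\lambda^2}$ in $C^2$. We place it so that the plane $z=0$ lies between two cells. **From now on all functions are also even in $z$.**

There is a constant $C_3$, independent of $C_2$, such that the horizontal diameter of $K$ is at most $\lambda^{C_3}/m$ and
$$|\bar f_1-\bar f_2|^2\le\frac{\lambda^{C_3}}m\int_K|\nabla f|^2.\tag{5}$$
Here $\bar f_1,\bar f_2$ are the means of $f$ over any two boundary circles. To obtain (5), apply the trace and Poincaré inequalities on each unscaled truncated cell, and average over the $m$ cells. We fix $C_2=C_3+200C_0$.

**Lemma 3.** *Let $\|\cdot\|$ be the ordinary $H^1(K)$ norm, and put $I_K=Im/2$.*

(a) *There is a subspace $\mathcal P_K\subset H^1(K)$ of codimension at most $I_K$ such that each $u\in\mathcal P_K$ has a vector $T_K\in\mathcal T$ with*
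$$q(u)\ge\lambda^{-C}\|u-T_K\cdot N\|^2-e^{-\lambda^2}\|u\|^2.$$

(b) *There is a subspace $\mathcal N_K\subset H^1_0(K)$ of dimension $I_K$ on which $q(u)\le-\lambda^{-C}\|u\|^2$.*

(c) *If $Ju=0$ on $K$, then $q(u)\ge-2e^{-\lambda^2}\|u\|^2$.*

*Proof.* By the Poincaré inequality, the ordinary norm and the norm of Section 2 are equivalent on truncated cells, up to a factor $\lambda^C$. Flattening the wings causes errors of size $\lambda^Ce^{-\ell}$. So we may prove (a) and (b) on the exact unscaled tower, with the norm of Section 2, allowing errors $\lambda^Ce^{-\ell/2}$. Let $P_\ell$ be a truncated cell. Let $\chi$ decrease linearly from $1$ to $0$ on $\ell/2\le s\le\ell$ in each wing.

(a) Each wing of $P_\ell$ is a strip of width $2\pi$. Write $u=\bar u(s)+u^\perp$ there, where $\bar u$ is the mean in $z$. Define $Eu$ on $P$ to be $\bar u(\min(s,\ell))+\chi u^\perp$ on the wings and $u$ elsewhere. The Poincaré inequality across the strips and the exponential decay of $\mu$ give
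$$q_P(Eu)\le q_{P_\ell}(u)+C\ell^{-1}\|u\|^2,\qquad \int_{P_\ell}u^2d\mu\le\int_P(Eu)^2d\mu+\ell^{-1}\|u\|^2 .$$

Write $u=T\cdot N+u'$, choosing $T\in\mathcal T$ linearly in $u$ so that $Eu'$ is orthogonal to $\mathcal T\cdot N$ in $L^2(\mu)$. This is possible, with $|T|\le C\|u\|$, because $E(T\cdot N)$ is exponentially close to $T\cdot N$.

Require $Eu'$ to lie in the subspace of Lemma 1(a). Then $\int(Eu')^2d\mu\le\lambda^Cq_P(Eu')$, and so
$$\|u'\|^2=q(u')+3\int u'^2d\mu\le(1+3\lambda^C)\,q(u')+C\lambda^C\ell^{-1}\|u'\|^2.$$
The constants here do not depend on $C_1$. For $C_1$ large we obtain $q(u')\ge\lambda^{-C}\|u'\|^2$.

The function $T\cdot N$ is a Jacobi field. Its normal derivative vanishes on the horizontal boundary arcs and is $O(|T|e^{-\ell})$ at $s=\ell$. Hence $|q(u)-q(u')|\le\lambda^Ce^{-\ell}\|u\|^2$.

Doing this on every cell imposes at most $Im/2$ conditions, by evenness, and produces vectors $T_1,\dots,T_m$. Take traces on the arcs between consecutive cells, away from the wings. Their Gauss images have length at least $\lambda^{-C}$. So $|T_j-T_{j+1}|$ is at most $\lambda^C$ times the sum of the two adjacent norms $\|u'\|$. Since $m\le\lambda^C$, (a) follows with $T_K=T_1$.

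(b) The functions of Lemma 1(b) vanish on the sides of the strips. Multiplying them by $\chi$ therefore raises $q$ by at most $C\ell^{-1}\|u\|^2$, and they still satisfy Lemma 1(b). Placing them in the cells gives an $(I-1)m/2$-dimensional space of even functions $v$ on which $q\le-\lambda^{-C}\|v\|^2$.

Number the cells by $j\in\mathbb Z/m$, so that $z\mapsto-z$ sends $j$ to $1-j$. Orient the tower so that $N_z>0$ in the upper half of each cell. Given numbers with $\gamma_{1-j}=-\gamma_j$, let $u_0=\gamma_jN_z$ on cell $j$. This function is continuous and even, and $q(u_0)=q(u_0,v)=0$.

Fix an invariant bump function $\beta\ge0$ on $D$ that vanishes on $\Gamma$ and on the wings. Choose it with $\|\beta\|\le\lambda^C$ and $\kappa:=\int_{\Gamma'}\beta\ge\lambda^{-C}$, where the integral uses spherical length. Let $\beta_j$ be its even extension across the interface between cells $j$ and $j+1$. Put
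$$w=\sum_j(\gamma_j-\gamma_{j+1})\beta_j,\qquad d^2=\sum_j(\gamma_j-\gamma_{j+1})^2 .$$
In the spherical metric, the outward derivative of $N_z$ is $-1$ at the top of a cell and $+1$ at the bottom. Hence $q(u_0,w)=-\kappa d^2$, and
$$q(v+u_0+\varepsilon w)\le-\lambda^{-C}\|v\|^2-2\varepsilon\kappa d^2+\varepsilon\lambda^Cd\,\|v\|+\varepsilon^2\lambda^Cd^2 .$$
Since $\sum\gamma_j=0$, we have $d^2\ge m^{-2}\sum\gamma_j^2$. Take $\varepsilon$ to be a sufficiently large negative power of $\lambda$. The right side is then at most $-\lambda^{-C}(\|v\|^2+\sum\gamma_j^2)$. Replacing $u_0$ by $\chi u_0$ causes an exponentially small error, since $N_z=O(e^{-s})$. This supplies the remaining $m/2$ dimensions.

(c) By (a) and (b), $H^1(K)=\mathcal P_K\oplus\mathcal N_K$. Choose $n\in\mathcal N_K$ with $u+n\in\mathcal P_K$. Since $Ju=0$ and $n$ vanishes on $\partial K$, we have $q(u,n)=0$. Thus
$$q(u)=q(u+n)-q(n)\ge-2e^{-\lambda^2}(\|u\|^2+\|n\|^2)+\lambda^{-C}\|n\|^2.\qquad∎$$

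## 4. Nets and blocks

We treat the two theorems together.

- In **case A** we work in $(\mathbb R/2\mathbb Z)\times\mathbb R\times(\mathbb R/2\pi\mathbb Z)$. All objects are invariant under the three coordinate reflections.
- In **case B** we work in $\mathbb R^2\times(\mathbb R/2\pi\mathbb Z)$. All objects are invariant under $z\mapsto-z$.

At stage $k$ we build a finite straight-line graph $\mathcal G_k$ in the $(x,y)$-base, called a *net*. Its vertices are crossings and forks, with directions as in Section 2, together with inner and outer leaves. We then thicken it to a surface $B_k$, called a *block*. In this section $\lambda=\lambda_k$.

The correction in Section 6 will move and turn each outer end of $B_{k-1}$ by at most $\delta_{k-1}^{1/2}$. The net $\mathcal G_k$ must begin with the resulting *adjusted rays*, whose initial points are its inner leaves. The constructions below allow arbitrary symmetric adjustments of this size.

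The nets will be *tame* in the following sense, for an absolute constant $C_0\ge1$.

- The diameter and the number of edges of $\mathcal G_k$ are at most $\lambda^{C_0}$.
- Edge lengths, angles, and distances between disjoint edges are at least $\lambda^{-C_0}$.
- Each edge has distance at least $\lambda^{-C_0}$ from every edge of a later net, except the edge continuing it.
- The acute angle at each crossing is at most $1/\lambda_0$.

### 4.1 Thickening

Orient the edges by increasing $|y|$ in case A and by increasing $x$ in case B. Keep in place the edges at inner leaves. In case A, center the first core at the origin. In case B, also keep in place the leftmost edge of each new line.

Process the remaining vertices in order. At each one, place a core with the prescribed wing directions, translated so that its incoming wings lie over the two incoming lines. This is possible because these lines are not parallel, and it respects the symmetries. The outgoing wings determine the outgoing lines. Join the cores and leaves by flat vertical *cylinders*, each the product of a segment with the $z$-circle. The result is $B_k$.

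Directions are unchanged, and each core shifts lines by at most $C\lambda^{C_3}/m$. By tameness and the choice of $C_2$, everything moves by less than $\lambda^{-100C_0}$. The sum of the horizontal diameters of the cores is also less than $\lambda^{-100C_0}$. The block $B_k$ is invariant under vertical translation by $2\pi/m$.

The *collars* of $B_k$ are the portions of length $L=\lambda^{-2C_0}$ of the cylinders at its outer boundary. Both constructions will have the following property for $k\ge1$:
$$\text{every path in }B_k\text{ from the inner boundary to a collar has length at least }\lambda/C\text{ in the cylinders.}\tag{6}$$

### 4.2 The net for Theorem A

Put $\lambda_0=1/h$ and $y_k=h-1/\lambda_k$. We describe the net in $0\le x\le1$, $y\ge0$, and extend it by reflection. A *trajectory* is a billiard path in this strip along which $y$ increases. It consists of *chords*, which are graphs of affine functions on $[0,1]$. After reflection, each bounce point becomes a crossing.

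Generation $0$ is one trajectory starting at the origin, at an angle $\alpha$ to the $x$-axis with $\sin\alpha=\lambda_0^{-2}$. Each trajectory of generation $k-1$ is stopped at its first bounce point with $y\ge y_k$. Two *children* start there, with angles given by (1), so that this point becomes a fork. The children form generation $k$.

Generation $k$ has $2^k\le\lambda^2$ trajectories. They satisfy $0.9\le\lambda^2\sin\alpha\le1.1$, because the accumulated factors $1\pm\tau$ and adjustments are close to $1$. We follow each child for $\lceil\lambda/2\rceil$ chords, which takes it past $y_{k+1}$.

Call a family of chords *$\eta$-generic* if:

1. endpoints on the same wall are at least $\eta$ apart, unless they are the same bounce point or fork point;
2. no three chords, pairwise without a common endpoint, have values within $\eta^3$ of one another at any $x$.

**Lemma 4.** *Let $\eta=\lambda^{-12}$. If generation $k-1$ is $\eta$-generic, the parameters $\tau$ can be chosen so that generations $k-1$ and $k$ together are $\eta$-generic.*

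*Proof.* Treat the forks one at a time. There are at most $C\lambda^3$ *old* chords, already fixed, and $C\lambda$ *new* ones. All slopes have size comparable to $\lambda^{-2}$.

Let the fork have ordinate $y_*$, and put $\sigma_i=\tan\alpha_i$. After total $x$-travel $\xi$, child $i$ has ordinate $y_*+\sigma_i\xi$. We have $|d\sigma_i/d\tau|\ge\lambda^{-2}/C$, and $\sigma_2-\sigma_1$ is comparable to $\lambda^{-4}$.

Since $\xi\le\lambda$, condition 1 holds among the new endpoints. For a new endpoint and an old one, it fails on a set of $\tau$ of measure at most $C\lambda^2\eta$. Discard these sets.

By condition 1, two chords without a common endpoint can be $\eta^3$-close only within $x$-distance $\eta^2$ of a crossing. So condition 2 can fail only if one chord passes within $C\eta^2$ of the crossing of the other two. There are three cases.

*Two old chords and one new.* The old crossing is fixed. By condition 1, the new chord can approach it only at $\xi\ge\eta$. The bad set has measure at most $C\lambda^2\eta$.

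*Two new chords and one old.* The new chords belong to different children. Their crossings occur at $\xi=j\pm d$, where $j\ge1$ is an integer and
$$d=j\,\frac{\sigma_2-\sigma_1}{\sigma_1+\sigma_2},\qquad y=y_*+\frac{2j\sigma_1\sigma_2}{\sigma_1+\sigma_2}.$$
Here $\partial_\tau d\ge j/2$, while $\partial_\tau y=O(j\lambda^{-4})$ because $y$ is even in $\tau$. The ordinate of this point minus that of an old chord is therefore monotone in $\tau$, with derivative at least $\lambda^{-2}/C$ in size. The bad set has measure at most $C\lambda^2\eta^2$.

*Three new chords.* Two belong to the same child, and these do not cross.

There are at most $C\lambda^7$ pairs and triples to consider. The total bad measure is at most $C\lambda^9\eta$, which is less than the length $\lambda^{-2}$ of the interval in (1). ∎

There are at most $C\lambda^6$ crossing, bounce and fork points. Choose $t_k$ in the middle third of $(y_k,y_{k+1})$, at distance at least $\eta$ from all their ordinates. Let $\mathcal G_k$ be the part of the trajectories from the inner leaves, or from the origin if $k=0$, up to $y=t_k$.

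Condition 1 bounds the angles below and keeps interior crossings at distance at least $\eta$ from the walls. Together with condition 2, it keeps each vertex at distance at least $\eta^3/2$ from the chords not containing it. With the choice of $t_k$, this gives tameness.

After thickening and adjustment, we replace generation $k$ by the trajectories continuing the adjusted rays, extending their first segments backwards to full chords. The chords have moved by less than $\lambda^{-50}$, so they are $\lambda_{k+1}^{-12}$-generic. The induction can therefore continue.

A path as in (6) changes $y$ by at least $1/(C\lambda)$. The ordinates covered by cores have total measure less than $\lambda^{-100}$, and the cylinders have slope at most $C\lambda^{-2}$. This proves (6).

### 4.3 The net for Theorem B

Put $n_k=2^{11k}\lceil\lambda_0^{22}\rceil$, which is comparable to $\lambda^{22}$. In the coordinates $\bar x=x/\lambda$ and $\bar y=y/\lambda^{21}$, generation $k$ consists of the $n_k$ lines
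$$\bar y=(1+t)(0.8-\bar x)+0.1+t^2/100,\qquad t=0,\tfrac1{n_k},\dots,1-\tfrac1{n_k}.$$
Let $\mathcal G_k$ be the part in $|x|\le\lambda$ of these lines and of the adjusted rays. The rays continue the older lines both to the left and to the right. We keep calling the resulting slightly broken paths *lines*.

Since $(\lambda_k/\lambda_{k-1})^{20}=1024$, the old lines stay in $|\bar y|<0.01$. For $\bar x\le0.8$ the new lines have $\bar y\ge0.1$. So they avoid all earlier nets and all left rays.

Two new lines cross at $\bar x=0.8+(t+t')/100$, where $\bar y\ge0.06$. A third, with parameter $t''$, misses this point by $|t''-t||t''-t'|/100$ in $\bar y$. Every new line crosses every old right ray in $0.84<\bar x<0.95$. Thus every pair of lines has crossed before $x=\lambda$, and all lines diverge from one another at both ends of the net.

A line of generation $k$ differs in slope from each other line of generation at most $k$ by at least $\lambda^{-2}/2$. At $x=\pm\lambda$ their ordinates differ by at least $\lambda^{-2}$. Subsequent changes of slope are $k$-negligible in total, and subsequent shifts total less than $\lambda^{-50}$. So divergence persists at all later stages, and the nets are tame.

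Property (6) holds because $|x|$ must increase from about $\lambda_{k-1}$ to about $\lambda_k$. For each line, *mark* its leftmost cylinder in the block where it first appears.

## 5. Linear estimates

Let $M_k$ be the abstract union of $B_0,\dots,B_k$, with corresponding boundary circles identified by their $z$-coordinates. The faces of the net can be colored in checkerboard fashion, and the reflections preserve the colors. So $M_k$ has an equivariant unit normal. All functions below are invariant, and each core carries the symmetries of its stabilizer.

Call a smooth compact invariant immersed surface $\Sigma$ *$k$-admissible* if it has the following two properties.

- There is an equivariant homeomorphism $\Psi:M_k\to\Sigma$, smooth on each block and equal to the identity on $B_k$, such that on each $B_j$
$$|\Psi-\mathrm{id}|+|d\Psi-\mathrm{id}|+\big||A_\Sigma|^2\circ\Psi-|A_{B_j}|^2\big|\le\delta_j^{1/2}.\tag{7}$$
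- We have $\|H\|_{C^2}\le\delta_k$ and $|\nabla^iA|\le\lambda_k^C$ for $i\le3$.

**Proposition 5.** *On a $k$-admissible surface, $J$ has a linear right inverse $\mathcal R:C^{0,1/2}\to C^{2,1/2}$ of norm at most $\lambda_k^C$. Each $\mathcal Rf$ is constant on every boundary circle. In case A it vanishes there.*

*Proof.* Identify $\Sigma$ with $M_k$ by $\Psi$. In case A put $\mathcal H=H^1_0(\Sigma)$.

In case B we add one constraint for each line $\Lambda$. Let $s$ be the ambient linear coordinate along its marked cylinder. Let $R_\Lambda$ be the normal component of the infinitesimal rotation about the vertical axis through the point $s=0$ of that segment. Let $\chi_\Lambda$ be a cutoff, depending only on $s$, that passes from $1$ to $0$ on a unit portion of the marked cylinder. Extend it by $1$ along $\Lambda$ to the left, and by $0$ everywhere else. Put
$$\rho_\Lambda=\chi_\Lambda R_\Lambda,\qquad f_\Lambda=J\rho_\Lambda,\qquad \mathcal H=\Big\{u\in H^1_0(\Sigma):\int uf_\Lambda=0\text{ for all }\Lambda\Big\}.$$

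The $f_\Lambda$ have disjoint supports, which avoid the cores. Rotations preserve mean curvature, so $|JR_\Lambda|\le\lambda_k^C|\nabla H|\le\lambda_k^C\delta_k$. Suppose $\Lambda$ has generation $j$. By (7), $f_\Lambda-\chi_\Lambda JR_\Lambda$ is supported in the marked cylinder and differs $j$-negligibly from $\pm(s\chi_\Lambda)''$, whose integral is $\pm2\pi$. The Poincaré inequality then shows that for $u\in\mathcal H$
$$\|u\|_{L^2(\text{marked cylinder})}^2\le\lambda_j^C\Big(\int_{\text{marked cylinder}}|\nabla u|^2+\delta_k\|u\|_{H^1(\Sigma)}^2\Big).\tag{8}$$

In both cases let $I_*$ be the sum of the numbers $I_K$ over the symmetry classes of cores. By Lemma 3(b) and (7), $\mathcal H$ has an $I_*$-dimensional subspace on which $q\le-\lambda_k^{-C}\|u\|_{H^1}^2$.

Let $\mathcal P\subset\mathcal H$ consist of the functions whose restriction to each core $K$ lies in $\mathcal P_K$. It has codimension at most $I_*$. For $u\in\mathcal P$ define, using the exponent of Lemma 3(a),
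$$\mathcal E=\int_{\text{cylinders}}|\nabla u|^2+\sum_j\sum_{K\subset B_j}\lambda_j^{-C}\|u-T_K\cdot N\|_{H^1(K)}^2 .$$
We claim that
$$\|u\|_{H^1(B_j)}^2\le\lambda_j^C\,\mathcal E\qquad(0\le j\le k).\tag{9}$$

Let $\bar u$ denote the mean of $u$ over a vertical circle. Along a cylinder of $B_j$, it varies by at most $\lambda_j^C\mathcal E^{1/2}$. On a boundary circle of a core, it differs from $T_K\cdot N$ by at most the same amount. At a crossing, $|T_K\cdot N|$ has equal values on opposite wings. At a fork, $T_K$ is parallel to the $y$-axis, so the six values agree up to a factor $1+\lambda_j^{-2}$.

In case A, follow a trajectory and its ancestors back to the core at the origin, where $\mathcal T=\{0\}$. This route meets at most one fork in each block, so the product of these factors is bounded. In case B, follow the line to its marked cylinder and use (8). Each route has at most $\lambda_j^C$ pieces. Hence, on the cylinders of $B_j$,
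$$|\bar u|^2\le\lambda_j^C\big(\mathcal E+\delta_k\|u\|_{H^1(\Sigma)}^2\big).$$
The same bound follows for $|T_K|^2$, by the lower bound on angles, and then for $\|u\|^2_{H^1(B_j)}$. Summing over $j$ and absorbing the last term gives $\|u\|_{H^1(\Sigma)}^2\le\lambda_k^C\mathcal E$. Substituting this back proves (9).

By Lemma 3(a), (7) and (9), every $u\in\mathcal P$ satisfies
$$q(u)\ge\mathcal E-\sum_j\lambda_j^C\delta_j^{1/2}\,\mathcal E\ge\tfrac12\mathcal E\ge\lambda_k^{-C}\|u\|_{H^1(\Sigma)}^2.$$
By the min-max principle, the $I_*$-th eigenvalue of $q$ on $\mathcal H$ is at most $-\lambda_k^{-C}$, and the next one is at least $\lambda_k^{-C}$.

So for each $f$ there is a unique $v\in\mathcal H$ with $Jv=f+\sum\kappa_\Lambda f_\Lambda$ for some numbers $\kappa_\Lambda$, and $\|v\|_{H^1}\le\lambda_k^C\|f\|_{L^2}$. In case A the sum is absent. Testing against cutoffs on the marked cylinders gives $|\kappa_\Lambda|\le\lambda_k^C\|f\|_{L^2}$.

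Set $\mathcal Rf=v-\sum\kappa_\Lambda\rho_\Lambda$. It is constant on each boundary circle, since $\Sigma$ is flat and vertical there. Schauder estimates on graphical patches of radius $\lambda_k^{-C}$ give the norm bound. ∎

The next estimate uses an Agmon weight.

**Proposition 6.** *Let $k\ge1$. Suppose that $Ju=0$ on $B_k$ and that $u$ is constant on each outer boundary circle. On each collar the $z$-mean $\bar u$ is affine, and on the outer half of the collar*
$$\|u-\bar u\|_{L^2}\le e^{-\lambda_k/C}\|u\|_{H^1(B_k)}.$$

*Proof.* Write $\lambda=\lambda_k$ and $u=u_0+w$, where $u_0$ is the average of $u$ over the $m$ vertical translations of $B_k$. Both summands are Jacobi fields, and so they are harmonic on the cylinders.

On a collar, $u_0-\bar u$ vanishes on the outer circle and has only frequencies of size at least $m$. By separation of variables, its $L^2$ norm on the outer half is at most $e^{-mL/2}\|u\|_{L^2}$. Moreover $mL\ge\lambda$.

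It remains to estimate $w$. Let $d(p)$ be the infimum of the length spent in cylinders by paths from the inner boundary to $p$. With the constant of (6), put
$$\varphi=\exp\big(\tfrac12\min(d,\lambda/C)\big)-1 .$$
This function is constant on each core and independent of $z$ on the cylinders. It satisfies $|\nabla\varphi|^2\le(1+\varphi^2)/2$. Since $\varphi w$ vanishes on $\partial B_k$,
$$q(\varphi w)=\int|\nabla\varphi|^2w^2.$$
On a cylinder $w$ has zero $z$-mean, so the cylinder contributes at least $\int\varphi^2w^2$ to the left side. By Lemma 3(c), the cores contribute at least $-2e^{\lambda-\lambda^2}\|w\|_{H^1}^2$. It follows that
$$\int_{\text{cylinders}}\varphi^2w^2\le2\|w\|_{H^1}^2.$$
By (6), $\varphi\ge e^{\lambda/C}$ on the collars, after enlarging $C$. ∎

## 6. The construction, and the proof of Theorem A

**The inductive step.** The surface $\Sigma_0=B_0$ is $0$-admissible. Suppose that $\Sigma_k$ is $k$-admissible, and write $\lambda=\lambda_k$ and $\delta=\delta_k$.

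The normal graph of $u$ over $\Sigma_k$ has mean curvature $H+Ju+\Xi(u)$, where $\Xi(0)=0$. On the ball of radius $\lambda^{-C}$ in $C^{2,1/2}$,
$$\|\Xi(u)-\Xi(v)\|_{C^{0,1/2}}\le\lambda^C\big(\|u\|_{C^{2,1/2}}+\|v\|_{C^{2,1/2}}\big)\|u-v\|_{C^{2,1/2}}.$$
By Proposition 5 and the contraction principle, the equation $u=-\mathcal R(H+\Xi(u))$ has a solution of norm at most $\lambda^C\delta$. Its graph is minimal.

Write $H=H'+H''$, where $H''$ is supported in the cores of $B_k$ and $H'$ vanishes on $B_k$. For $k=0$ we have $H'=0$. Since $\|H''\|_{C^2}\le e^{-\lambda^2}$,
$$u=-\mathcal RH'+O(\lambda^C\delta^2).$$
Apply Proposition 6 to $\mathcal RH'$. On the outer half of each collar, $u$ is within $\lambda^C\delta^2$ in $L^2$ of an affine function $l(s)$. Here $s$ is the distance to the boundary, and the coefficients of $l$ are $O(\lambda^C\delta)$.

Both $u$ and $l$ solve the minimal surface equation over the flat collar. Interior estimates therefore give
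$$\|u-l\|_{C^6(L/8\le s\le L/4)}\le\lambda^C\delta^2.$$
Interpolate from $u$ to $l$ on this interval, keeping $l$ for $s\le L/8$. The modified surface is flat and vertical near its boundary, and it satisfies
$$\|H\|_{C^2}\le\lambda^C\delta^2\le\delta^{2^{1/4}}=\delta_{k+1}.$$

Its ends define the adjusted rays of Section 4. Build $B_{k+1}$ from them and attach it. This gives a smooth surface $\Sigma_{k+1}$.

We check that $\Sigma_{k+1}$ is $(k+1)$-admissible. Step $i$ changes the quantities in (7) by at most $\lambda_i^C\delta_i$, and $\sum_{i\ge j}\lambda_i^C\delta_i\le\delta_j^{1/2}$. This proves (7), and hence $|A|\le\lambda^C$. The bounds on the derivatives of $A$ are explicit on the modified collars and on $B_{k+1}$. Elsewhere they follow from the bound on $|A|$ by interior estimates for minimal surfaces. In particular, their exponents do not grow with $k$.

**The limit.** Let $M_\infty=\bigcup M_k$. The maps $\Psi_k:M_k\to\Sigma_k$ converge in $C^1$ on each block to a map $\Psi$ that satisfies the first two bounds in (7). On any fixed compact set, the surfaces $\Sigma_k$ are eventually minimal and have bounded curvature. So $\Psi$ parametrizes a smooth immersed minimal surface $\Sigma_\infty$ without boundary. It has $|A|\le\lambda_j^C$ on $\Psi(B_j)$, and $\Psi$ is intrinsically $2$-bi-Lipschitz.

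Let $M$ be the preimage of $\Sigma_\infty$ in $\mathbb R^3$. It is connected, because the lifted net and the lifted towers are connected.

**Completeness.** A divergent path in $M_\infty$ crosses $B_k$ from its inner to its outer boundary for every large $k$. By (6) it has infinite length. So $\Sigma_\infty$ and its covering $M$ are complete.

**Injectivity.** Suppose that $\Psi(p)=\Psi(p')$, with $p\in B_j$, $p'\in B_{j'}$ and $j\le j'$. Then the ambient distance between $p$ and $p'$ is at most $2\delta_j^{1/2}$. By tameness there are two possibilities.

- The points lie in one cylinder, or in two cylinders that continue one another.
- The points lie in the union of a core and its adjacent cylinders. This union is exponentially close to part of a scaled tower, to which (3) applies.

In either case their intrinsic distance is $j$-negligible. But the intrinsic ball of radius $\lambda_j^{-C}$ about $p$ in the limit surface is a graph, by the curvature bound. Hence $p=p'$.

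**Properness.** In case A, $h-|y|$ is comparable to $1/\lambda_k$ on the compact set $\Psi(B_k)$. So $M$ lies in the open slab and is properly embedded in it. Each block contains full chords on both sides of $y=0$. Hence every point of the planes $y=\pm h$ is a limit of points of $M$. This proves Theorem A. ∎

In case B, $\Psi(B_k)$ has distance at least $\lambda_k/C$ from the $z$-axis for $k\ge1$. So $M$ is properly embedded in $\mathbb R^3$.

## 7. Proof of Theorem B

We first show that the quotient $\Sigma_\infty$ is hyperbolic. Let $f$ be a compactly supported smooth function on it, with Dirichlet integral $\mathcal D$. Since $\Psi$ is bi-Lipschitz, we may compute on the blocks.

For a line $\Lambda$, let $\bar f_\Lambda$ be the mean of $f$ over the left boundary circle of its marked cylinder. Let $\mathcal D_\Lambda$ be the Dirichlet integral over all cylinders and cores along $\Lambda$. Each piece belongs to at most two lines, so $\sum_\Lambda\mathcal D_\Lambda\le C\mathcal D$.

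Let $\Lambda$ and $\Lambda'$ have generations $k$ and $k+1$. They cross in $B_{k+1}$, so their marked cylinders are joined by a chain of pieces along these two lines. The cylinders in the chain have total length at most $C\lambda_k^{21}$. The constants in (5), summed over the cores in the chain, total at most $1$. By the Cauchy–Schwarz inequality,
$$|\bar f_\Lambda-\bar f_{\Lambda'}|^2\le C\lambda_k^{21}(\mathcal D_\Lambda+\mathcal D_{\Lambda'}).$$

Let $F_k$ be the average of $\bar f_\Lambda$ over generation $k$. Averaging over all pairs $(\Lambda,\Lambda')$ gives
$$|F_k-F_{k+1}|^2\le C\lambda_k^{21}n_k^{-1}\mathcal D\le C\lambda_k^{-1}\mathcal D.$$
Since $F_k=0$ for large $k$ and $\sum\lambda_k^{-1/2}<\infty$, we obtain $|F_0|^2\le C\mathcal D$. Thus $\Psi(B_0)$ has positive capacity, and $\Sigma_\infty$ is hyperbolic.

The left ray of any line meets no other line. It gives an end of $\Sigma_\infty$ that is bi-Lipschitz to a flat half-cylinder, and hence conformal to a punctured disk. Fill in one such puncture $p$. A point has zero capacity, so $\Sigma_\infty\cup\{p\}$ is still hyperbolic. Its Green function with pole at $p$ is a nonconstant positive harmonic function on $\Sigma_\infty$. Lifting it to $M$ proves Theorem B. ∎
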